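\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\K{\mathbb K}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\Gm{\mathbb G_m}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cI{\mathcal I}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\fa{\mathfrak a}
\def\fn{\mathfrak n}
\def\M{\mathfrak M}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\ze{\zeta}
\def\lra{\longrightarrow}
\def\ov#1{\overline{#1}}
\def\wt#1{\widetilde{#1}}
\def\wh#1{\widehat{#1}}
\def\lr#1{\langle{#1}\rangle}
\def\eff{\mathrm{eff}}
\def\main{\mathrm{main}}
\def\ev{\mathrm{ev}}
\def\Gr{\mathrm{Gr}}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}
\def\Res{\operatorname{Res}}

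\begin{document}

\title{Desingularizing the Moduli Spaces of Genus-One Stable Maps\\
into Grassmannians and Other Hermitian Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Vakil and Zinger resolved the main component of the space of genus-one stable maps into $\P^n$
by an explicit sequence of blowups.
We extend their construction to every compact Hermitian symmetric target, that is, to every product of
Grassmannians, quadrics, Lagrangian Grassmannians, spinor varieties, and
the two exceptional cominuscule varieties.
The result holds in all degrees and in all characteristics other than two.
The blowup loci are smooth, the weights are at most two, the final boundary has normal crossings,
and every irreducible component of the moduli space is resolved along the way.
For Grassmannians, we give a second construction which uses only ordinary blowups,
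respects linear embeddings, and works in all characteristics.
An example shows that the first construction does not extend to all flag varieties.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Applications}

The moduli space $\ov\M_{0,k}(X,\beta)$ of genus-zero stable maps is smooth for every flag variety~$X$.
In genus one this fails already for $X=\P^n$.
Vakil and Zinger \cite[Theorem~1.1]{VZ} showed how to repair the failure in that case.
They blow up the loci of maps that contract a genus-one subcurve, starting with the most degenerate one.
Each blowup locus is smooth when its turn comes, and the end result is a desingularization of the main component.

Hu and Li \cite{HL} reproved this theorem by finding local equations for $\ov\M_{1,k}(\P^n,d)$.
Ranganathan, Santos-Parker, and Wise gave it a modular interpretation \cite{RSW1} and
proved an analogue for logarithmic maps to toric varieties \cite{RSW2}.
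Maps relative to a hyperplane are treated in~\cite{BNR}, and
genus-two maps into $\P^n$ in \cite{HLN} and~\cite{BC}.
Cobos Rabano, Mann, Manolache, and Picciotto \cite{CMMP} define reduced invariants in all genera
for many GIT quotients, including Grassmannians, by blowing up sheaves.
The spaces they obtain need not be smooth.
We know of no earlier explicit desingularization in genus one
for a Grassmannian other than a projective space.

Such targets present a difficulty that $\P^n$ does not: a nonconstant map from a
{\it smooth} genus-one curve can be obstructed.
This happens, for example, if its image lies on a line in a quadric of dimension at least three.
Thus even the space of maps with smooth domains is singular in general, and
no modification of the moduli space of domain curves can resolve it.
For a fixed smooth domain over~$\C$, the space of maps is known to be irreducible in large degree
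if $X$ is a Grassmannian \cite{Br} and, more generally, a minuscule variety or a quadric~\cite{PP}.

In this paper we desingularize $\ov\M_{1,k}(X,\beta)$ for all products $X$ of cominuscule varieties.
Over~$\C$, these are the compact Hermitian symmetric spaces.
As in~\cite{VZ}, the point in characteristic zero is that the construction is explicit.
In positive characteristic, no general theorem provides a resolution at all.
The desingularization inherits the torus action from~$X$, and the direct images of
ample line bundles on $X$ are vector bundles on it.
These are the two properties used in \cite{VZ} to make the reduced genus-one invariants of
complete intersections in $\P^n$ accessible to localization.

\subsection{Description of the Desingularization}
\label{descr_subs}

We work over an algebraically closed field~$\K$.
Let $X=X_1\times\ldots\times X_\rho$, where each factor is one of
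$$\Gr(r,N),\qquad \mathrm{OG}(r,2r),\qquad \mathrm{LG}(r,2r),\qquad Q^n~(n\ge3),\qquad E_6/P_1,\qquad E_7/P_7.$$
Fix a nonzero effective curve class $\beta=(d_1,\ldots,d_\rho)$ and an integer $k\ge0$. Let
$$M=\ov\M_{1,k}(X,\beta),$$
with its standard scheme structure.
This is a proper algebraic stack with finite stabilizers~\cite{AO}.
In characteristic zero, $M$ and all of its blowups below are Deligne-Mumford stacks.
For a stable map $f\colon C\to X$, we put
$$h(f)=\dim H^1(C,f^*TX).$$
The open substack $M^{\eff}=\{h=0\}$ is smooth over the stack of prestable curves
and has pure dimension $\lr{c_1(X),\beta}+k$.
We denote its closure by~$M^{\main}$.
For $X=\P^n$, this is the main component of~\cite{VZ}.
It is nonempty whenever all $d_c$ are large:
take a genus-one double cover of a very free rational curve and attach lines to it.

The {\it core} of $C$ is its smallest connected subcurve of genus one.
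The rest of $C$ consists of trees of rational curves attached to the core.
We call such a tree {\it active} if $f$ is not constant on it.
The {\it type} of $f$ is the tuple
$$\si(f)=\big(h(f);d_0,m,J\big),$$
where $d_0$ is the total degree of $f$ on the core, $m$ is the number of active trees,
and $J\subset\{1,\ldots,k\}$ is the set of marked points not on the active trees.
Let $\cA$ be the finite set of types with $h>0$ that occur, and let $M_\si$ be the set of maps of type $\si\in\cA$.
We will see that $M_\si$ is locally closed and is smooth in its reduced structure.
An ordering $\si_1<\ldots<\si_p$ of $\cA$ is {\it admissible} if
$$M_{>j}\equiv M-\big(M_{\si_1}\cup\ldots\cup M_{\si_j}\big)$$
is open for every~$j$.
For example, one can order first by decreasing~$h$ and then by increasing
$$\lambda(\si)\equiv 2d_0+m+|J|,$$
breaking ties arbitrarily.

Near $M_\si$, let $\cI$ be the ideal of~$M_\si$.
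Let $\cT\subset\cI$ be the ideal generated by the smoothing parameters of the $m$ nodes
joining the active trees to the core.
We define thickenings $M_{\si,n}$ of $M_\si$, for $n\ge1$, by the ideals
\begin{equation}\label{filt_e}
\cI_{\si,n}=\begin{cases}
\cI^n,&\hbox{along the components of $M_\si$ where}~\cT=\cI;\\
\sum_{a+2b\ge n}\cI^a\cT^b,&\hbox{along the other components}.
\end{cases}
\end{equation}
In the second case, the smoothing parameters have weight two and the other normal directions have weight one.

The construction starts with $M^0=M$.
Suppose $\pi_j\colon M^j\to M$ has been defined and is an isomorphism over~$M_{>j}$.
The schematic closures in $M^j$ of the substacks $M_{\si_{j+1},n}$ determine a filtration of
the structure sheaf by ideals.
We take $M^{j+1}$ to be the weighted blowup of $M^j$ along this filtration;
see Subsection~\ref{blcone_subs}.
The blowup locus is thus the proper transform of the closure of~$M_{\si_{j+1}}$.
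Let $\wt M=M^p$ and $\wt\pi=\pi_p$.

\begin{thm}
\label{main_thm}
Suppose the characteristic of $\K$ is not $2$, $X$ is a product of cominuscule varieties,
$\beta$ and $k$ are as above, and $<$ is an admissible ordering of~$\cA$.
\begin{enumerate}
\item[(1)] The stack $\wt M$ is smooth and proper, does not depend on~$<$,
and carries an action of the connected automorphism group of~$X$.
The morphism $\wt\pi\colon\wt M\to M^{\main}$ is an isomorphism over $M^{\eff}$, whose preimage is dense.
The complement in $\wt M$ of the unobstructed maps with smooth domains is a normal crossings divisor.
\item[(2)] The blowup locus at the step $\si$ is smooth and maps birationally onto the closure of~$M_\si$.
Every irreducible component of $M$ is desingularized by a connected component
of $\wt M$ or of one of the blowup loci.
\item[(3)] If $\cL$ is an ample line bundle on $X$, then the direct image of $\ev^*\cL$ from
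the universal curve over $\wt M$ is locally free of rank $\lr{c_1(\cL),\beta}$.
\item[(4)] If $X=\P^n$, all the blowups are ordinary and $\wt M$ is the desingularization of~\cite{VZ}.
\end{enumerate}
\end{thm}

For Grassmannians the weights can be avoided.
We view $\Gr(r,N)$ as the variety of rank-$r$ quotients of~$\K^N$, with universal quotient bundle~$Q$.
Replace $h(f)$ in the definition of the type by
$$h'(f)=\dim H^1(C,f^*Q),$$
and replace \eqref{filt_e} by $\cI_{\si,n}=\cI^n$.
We denote the result of the corresponding sequence of ordinary blowups by $\wh\M_{1,k}(\Gr(r,N),d)$.
For $r=1$, this is again the space of~\cite{VZ}.

\begin{thm}
\label{gr_thm}
Suppose $\K$ has any characteristic, $0<r<N$, $d\ge1$, and $k\ge0$.
\begin{enumerate}
\item[(1)] Statements (1)--(3) of Theorem~\ref{main_thm} hold for $\wh\M_{1,k}(\Gr(r,N),d)$,
with the maps satisfying $h'=0$ in place of the unobstructed maps.
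If $d\ge N$, the closure of $\{h'=0\}$ is the closure of the space of all maps with smooth domains.
\item[(2)] If $r<N'\le N$ and $\Gr(r,N')\subset\Gr(r,N)$ is induced by a surjection $\K^N\to\K^{N'}$, then
$\wh\M_{1,k}(\Gr(r,N'),d)$ is the scheme-theoretic preimage of $\ov\M_{1,k}(\Gr(r,N'),d)$
in $\wh\M_{1,k}(\Gr(r,N),d)$.
\end{enumerate}
\end{thm}

Thus the first three parts of \cite[Theorem~1.1]{VZ} hold for all Grassmannians.
The fourth part, that the fibers of the desingularization are connected, does not.
Nor can the target in Theorem~\ref{main_thm} be an arbitrary flag variety.

\begin{prp}
\label{ex_prp}
Let $\K=\C$ and $k=0$.
\begin{enumerate}
\item[(1)] If $X=\Gr(3,6)$ and $d\ge7$, then $M^{\main}$ is not unibranch.
Every desingularization of it has a disconnected fiber.
\item[(2)] If $X$ is the variety of flags $S_1\subset S_2\subset S_3\subset S_4\subset\C^6$, with $\dim S_i=i$,
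and $\beta=(2,4,6,4)$, then some $M_\si$ is singular at a point
which is not in the closure of any $M_\tau$ with $\tau\in\cA-\{\si\}$.
\end{enumerate}
\end{prp}

We do not know whether a finer stratification leads to an explicit desingularization for all flag varieties.

\subsection{Outline of the Proof}

The big cell of a cominuscule variety is a vector space~$\fn$.
In Section~\ref{loc_sec}, we treat a map into $X$ as a meromorphic function with values in~$\fn$.
The residue theorem then gives local equations for $M$ of the form
$$\sum_i\ze_iq_i(x_i)=0,$$
where the $q_i$ are quadratic maps in separate groups of variables and
the $\ze_i$ are monomials in the smoothing parameters of the nodes.
For $\P^n$ these are equivalent to the equations of~\cite{HL}, where the same monomials appear.
Describing maps by their principal parts is a familiar device for rational curves; see~\cite{BHMM}.

Section~\ref{cone_sec} contains the main step.
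If a variable $x_i$ belonging to the core is nonzero, some of the equations can be solved.
We show that the remaining equations have the same form, with the $q_i$ taken from a short list.
When no further elimination is possible, the equations are weighted homogeneous in the directions normal to~$M_\si$.
So $M$ is locally a cone along each stratum.

Up to smooth morphisms, the blowup of a cone is the product of a line and the complement of the vertex.
Each blowup therefore removes one stratum and creates no new singularities.
This principle underlies the work of MacPherson and Procesi \cite{MP} on conical stratifications.
We apply it in Section~\ref{bl_sec}, using the description of weighted blowups in \cite{QR} and~\cite{Wl}.
Sections~\ref{gr_sec} and~\ref{ex_sec} contain the proofs of Theorem~\ref{gr_thm} and Proposition~\ref{ex_prp}.
The characteristic is not $2$ in Sections~\ref{loc_sec}--\ref{bl_sec}.

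\section{Local Equations}
\label{loc_sec}

\subsection{Maps and Principal Parts}
\label{polar_subs}

In this subsection, $X=G/P$ is a single cominuscule variety.
Here $G$ is simple and adjoint and $P$ is the maximal parabolic subgroup of a cominuscule simple root~$\alpha$.
The opposite parabolic subgroup is $P^-=\fn\rtimes L$, where $\fn$ is a vector group
on which the Levi subgroup $L$ acts linearly.
We identify $\fn$ with its orbit through the base point~$o$, the big cell.
The complement $D$ of $\fn$ is the Schubert divisor, and its class generates the Picard group.

Let $e\in\fn$ be a root vector for $-\alpha$ and let $\wh Y=L\cdot e$.
This is the cone of nonzero highest weight vectors in~$\fn$.
We use the following standard facts; see \cite{LM} for the geometry of~$\wh Y$.
The variety $\wh Y$ and the orbit map $L\to\wh Y$ are smooth, and
\begin{equation}\label{index_e}
c_1(X)=\big(1+\dim\wh Y\big)D.
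\end{equation}
There are a decomposition $\fn=\K\oplus U\oplus O$ and a quadratic map $q\colon U\to O$
such that the nonzero multiples of the vectors $(1,y,q(y))$ form a dense open subset of~$\wh Y$.
To describe~$q$, we introduce six kinds of quadratic maps.
Below $E$ and $E'$ are vector spaces and $\iota$ denotes contraction.
\begin{enumerate}
\item[(a)] $E\oplus E'\to E\otimes E'$, \ $(a,b)\mapsto a\otimes b$.
\item[(b)] $E\oplus E\to\Lambda^2E$, \ $(a,b)\mapsto a\wedge b$.
\item[(c)] $E\to\Sym^2E$, \ $a\mapsto a^2$.
\item[(d)] $\K\oplus E\to E$, \ $(c,v)\mapsto cv$, \ and \ $\Lambda^2E\oplus E^*\to E$, \ $(a,b)\mapsto\iota_ba$.
\item[(e)] $\Lambda^2E\to\Lambda^4E$, \ $a\mapsto\frac12a\wedge a$, \ where $\dim E=5$.
\item[(f)] $\K\oplus\Lambda^2E\oplus\Lambda^4E\to\Lambda^4E\oplus E$, \
$(c,a,b)\mapsto\big(cb-\frac12a\wedge a,\iota_ba\big)$, \ where $\dim E=5$
and $\Lambda^4E$ is identified with~$E^*$.
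\end{enumerate}
The domain in (f) is a half-spin representation of $\mathrm{Spin}_{10}$, and
the ten components of the map span the quadrics vanishing on the pure spinors.
The maps $q$ are as follows.
\begin{center}
\begin{tabular}{l|l|l}
$X$&$\wh Y$&$q$\\ \hline
$\Gr(r,r+s)$&rank-one tensors in $\K^r\otimes\K^s$&(a), of dimensions $r-1$ and $s-1$\\
$\mathrm{OG}(r,2r)$&decomposable vectors in $\Lambda^2\K^r$&(b), $\dim E=r-2$\\
$\mathrm{LG}(r,2r)$&squares in $\Sym^2\K^r$&(c), $\dim E=r-1$\\
$Q^n$&isotropic vectors in $\K^n$&sum of $n-2$ maps (c), $\dim E=1$\\
$E_6/P_1$&pure spinors in $\K^{16}$&(e)\\
$E_7/P_7$&cone over $E_6/P_1$ in $\K^{27}$&(f)
\end{tabular}
\end{center}
These parametrizations are the expansions $e+[y,e]+\frac12[y,[y,e]]$ of a unipotent orbit in
a Chevalley basis, and they are valid over~$\Z[1/2]$.
The kind (d) arises only in the course of the proof. We put
$$\hat q\colon\K\oplus U\lra\K\oplus U\oplus O,\qquad \hat q(c,y)=\big(c^2,cy,q(y)\big).$$
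The restriction of $\hat q$ to $\{c\ne0\}$ is an \'etale map onto a dense open subset of~$\wh Y$.

The rule $\ell(z)=e/z$ extends to a morphism $\ell\colon\A^1\to X$, which parametrizes part of the Schubert line.
It meets $D$ only at $z=0$, transversally, in the point~$s_\alpha o$.
The $P^-$-orbit $D^\circ$ of this point contains the open Bruhat cell of~$D$.
Hence $D^\circ$ is open and dense in $D$ and the orbit map $P^-\to D^\circ$ is smooth.
It follows that
\begin{equation}\label{Phi_e}
\Phi\colon P^-\times\A^1\lra X,\qquad \Phi\big((x,l),z\big)=(x,l)\cdot\ell(z)=x+\frac{l\cdot e}{z},
\end{equation}
is smooth along the scheme $\Phi^{-1}(D)=\{z=0\}$ and maps it onto~$D^\circ$.

\begin{lmm}
\label{polar_lmm}
Let $\cC\to S$ be a family of nodal curves and $\Delta$ a relative effective Cartier divisor in its smooth locus.
Restriction to $\cC-\Delta$ gives a bijection between
\begin{enumerate}
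\item[(i)] morphisms $f\colon\cC\to X$ with $f^{-1}(D)=\Delta$ as schemes and $f(\Delta)\subset D^\circ$, and
\item[(ii)] sections of $\fn\otimes\cO(\Delta)$ whose restriction to $\Delta$ is
a morphism to $\wh Y$ in any local trivialization of~$\cO(\Delta)$.
\end{enumerate}
\end{lmm}

\begin{proof}
The open subset $\cC-\Delta$ is schematically dense.
So extensions from it are unique, and we may work \'etale-locally near a point of~$\Delta$.
A morphism as in (i) lifts locally through~$\Phi$.
It thus equals $x+(l\cdot e)/z$ with $x$ and $l$ regular and $z$ an equation of~$\Delta$.
This is a section as in~(ii).

Conversely, write a section as in (ii) as $u/z$, where $z$ is an equation of~$\Delta$.
Since $L\to\wh Y$ and $L$ are smooth, there is locally a morphism $l\colon\cC\to L$ with $l\cdot e=u$ on~$\Delta$.
Then $x=(u-l\cdot e)/z$ is regular, and $\Phi((x,l),z)$ is a morphism as in~(i).
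\end{proof}

The divisor $\Delta$ need not be reduced.
This is what allows inseparable maps in positive characteristic.

\subsection{Presentations of the Moduli Space}
\label{pres_subs}

We now return to a product $X$ and fix a point $[C,f]$ of~$M$.
Let $\Gamma$ be the tree whose root is the core, whose other vertices are the components of $C$ outside the core,
and whose edges are the separating nodes.
Let $B$ be the affine space with one coordinate $t_e$ for each node $e$ of~$C$, separating or not.
For a vertex~$v$, let $\ze_v$ be the product of the $t_e$ along the path from the root to~$v$.
In particular, $\ze_v=1$ if $v$ is the root.

Suppose we are given a finite set $I$, a vertex $v(i)$ for each $i\in I$, and
quadratic maps $q_i\colon U_i\to O$ with a common target. We write $\ze_i=\ze_{v(i)}$ and put
\begin{equation}\label{model_e}
F=\sum_{i\in I}\ze_iq_i(x_i),\qquad
V=\{F=0\}\subset B\times\prod_{i\in I}U_i\times\A^b.
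\end{equation}
We call the coordinates on $\A^b$ {\it free}.
We call $i$ a {\it root index} if $v(i)$ is the root.

\begin{dfn}
\label{pres_dfn}
A {\tt presentation} of $M$ at $f$ consists of a scheme $V$ as in~\eqref{model_e}, a pointed scheme $(W,w)$,
a smooth morphism $\phi\colon W\to M$ with $\phi(w)=[C,f]$, and an \'etale morphism $\psi\colon W\to V$ such that
\begin{enumerate}
\item[(P1)] the map $f$ is nonconstant on each $v(i)$, the $t_e$ pull back to smoothing parameters of the nodes,
and the dual graph at each point of $W$ is obtained from that of $f$ by contracting the edges with $t_e\ne0$;
\item[(P2)] at each point of $W$, the number $h$ is the dimension of the cokernel of the derivative of $F$
along the fibers over~$B$.
\end{enumerate}
\end{dfn}

\begin{prp}
\label{pres_prp}
There is a presentation of $M$ at $f$ whose equations form a separate system for each factor of~$X$.
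The system of a factor with quadratic map $q$ is
\begin{equation}\label{hat_e}
\sum_i\ze_i\,\hat q(c_i,y_i)=0.
\end{equation}
If this system has a root index, then $c_i(w)\ne0$ for some root index~$i$.
\end{prp}

\begin{proof}
We write out the case of one factor.
For a product, one uses a separate divisor for each factor; these divisors are allowed to meet.

(1) By the dimension part of Kleiman's theorem~\cite{Kl}, which holds in all characteristics,
we may translate $D$ so that $f^{-1}(D)$ is finite, avoids the nodes, and is mapped into~$D^\circ$.
These conditions are open in~$M$.
The stack of prestable pointed curves with a degree-$d$ divisor in the smooth locus
is smooth over the stack of prestable pointed curves.
Let $(S,0)$ be a smooth affine chart of it at $(C,f^{-1}(D))$, with universal family $\pi\colon\cC\to S$ and divisor~$\Delta$.
We shrink $S$ in the \'etale topology whenever needed.
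We can thus assume that $S$ is \'etale over the product of $B$ and an affine space, as in~(P1).
We can also assume that there are a generator $\eta$ of $\pi_*\omega_{\cC/S}$ and a section of $\pi$ disjoint from~$\Delta$.

(2) For a separating node $e$, let $R_e\subset\cC$ be the divisor over $\{t_e=0\}$
swept out by the genus-zero side of~$e$.
On each fiber, $\eta$ vanishes exactly on the rational trees.
Since $\cC$ is smooth, the divisor of $\eta$ is a combination of the~$R_e$.
A general fiber of $R_e$ is a copy of $\P^1$ on which both $\omega_{\cC/S}$ and $\cO(R_e)$ have degree~$-1$.
Thus the divisor of $\eta$ is $\sum_eR_e$.
Near a smooth point of $C$ on the vertex~$v$, the form $\eta$ is therefore $\ze_v$ times a generator of~$\omega_{\cC/S}$.

(3) We may assume that $\Delta$ is a disjoint union of pieces~$\Delta_\nu$,
each having a single point over $0$ and an equation~$z_\nu$.
Let $v(\nu)$ be the vertex containing this point and $A_\nu=\pi_*\cO_{\Delta_\nu}$.
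By~(2) and duality for the finite flat morphism $\Delta_\nu\to S$,
\begin{equation}\label{pair_e}
\Res_{\Delta_\nu}\frac{aa'\eta}{z_\nu}=\ze_{v(\nu)}\lr{a,a'}_\nu\qquad\forall\,a,a'\in A_\nu,
\end{equation}
where $\lr{\cdot,\cdot}_\nu$ is a perfect symmetric pairing. We have an exact sequence
\begin{equation}\label{res_e}
0\lra\cO_S\lra\pi_*\cO(\Delta)\lra\bigoplus_\nu A_\nu\lra R^1\pi_*\cO_\cC\approx\cO_S,
\end{equation}
and the same sequence after any base change.
Its last arrow is $(a_\nu)\mapsto\sum_\nu\Res(a_\nu\eta/z_\nu)$.
Its first arrow is split by evaluation along the chosen section.
By Lemma~\ref{polar_lmm}, a map near $f$ with divisor $\Delta$ is thus the same as
a value in $\fn$ along this section together with morphisms $u_\nu\colon\Delta_\nu\to\wh Y$ such that
\begin{equation}\label{reseq_e}
\sum_\nu\Res_{\Delta_\nu}\frac{u_\nu\eta}{z_\nu}=0\in\fn.
\end{equation}

(4) On a fixed curve, the tuples $(\Delta,(u_\nu))$ form a smooth variety of dimension $d(1+\dim\wh Y)$.
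By~\eqref{index_e}, this number is $\chi(f^*TX)$.
If the derivative of the left side of \eqref{reseq_e} on this variety has rank~$\varrho$, then
$$\dim H^0(C,f^*TX)=\chi(f^*TX)-\varrho+\dim\fn.$$
So $h=\dim\fn-\varrho$. This applies to all maps near~$f$.

(5) After translating by a general element of~$L$, the values of the $u_\nu$ for $f$ lie in the image of $\hat q|_{c\ne0}$.
Since this map is \'etale, we can write \'etale-locally
$$u_\nu=\hat q(c_\nu,y_\nu),\qquad c_\nu\in A_\nu^\times,\quad y_\nu\in A_\nu\otimes U,$$
and use $c_\nu$ and $y_\nu$ as coordinates.
Each $A_\nu$ has an orthonormal basis \'etale-locally on~$S$.
Let $I$ be the union of these bases, and let $c_i\in\K$ and $y_i\in U$ be the coefficients of the $c_\nu$ and~$y_\nu$.
Each component of $\hat q$ is a quadratic form, so \eqref{pair_e} turns \eqref{reseq_e} into~\eqref{hat_e}.
Step (4) gives~(P2). The last claim holds because each $c_\nu$ is a unit.
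\end{proof}

\section{The Conical Structure of the Moduli Space}
\label{cone_sec}

\subsection{Two Elimination Rules}

In this subsection we describe two ways of simplifying a presentation.
Call two pointed schemes of the form \eqref{model_e} {\it equivalent} if they have a common \'etale neighborhood over~$B$
and the number of variables minus the number of equations is the same for both.
The dimension in (P2) is determined by this difference and the tangent space to the fiber of $V\to B$.
So we can replace $V$ in a presentation by an equivalent scheme which involves no new vertices.

A variable that no longer appears in $F$ will be regarded as free, and an index with $q_i=0$ will be dropped.
If $q_i$ is a sum of quadratic maps in separate variables, we replace $i$ by several indices with the same vertex.

\begin{lmm}
\label{hat_lmm}
Let $q\colon U\to O$ be any quadratic map.
Suppose $1$ is a root index of the system \eqref{hat_e} and $c_1(w)\ne0$.
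Then there is another root index, say~$2$, and the system is equivalent to
$$\sum_{i\ne1,2}\ze_i\,q(y_i)=0.$$
\end{lmm}

\begin{proof}
Let $\lr{a,a'}=\sum_i\ze_ia_ia_i'$ be the bilinear form on $\K^I$ with coefficients depending on~$t$.
The equations are
$$\lr{c,c}=0,\qquad\lr{c,y}=0\in U,\qquad\sum_i\ze_iq(y_i)=0.$$
All $t_e$ vanish at~$w$, so the first equation forces the existence of a second root index.
The same equation determines $c_1$ \'etale-locally in terms of $t$ and the other~$c_i$.
We work on the hypersurface it defines.

Let $\delta_i$ be the standard basis of~$\K^I$.
The vectors $\delta_1\pm\sqrt{-1}\,\delta_2$ are isotropic.
Since $c_1(w)\ne0$, one of them, say~$n$, satisfies $\lr{c,n}\ne0$ at~$w$.
Then $\lr{c-n,c-n}=-2\lr{c,n}$ is a unit.
The reflection in $c-n$ is thus defined near~$w$, preserves the form, and takes $c$ to~$n$.
We apply it to $y\in\K^I\otimes U$, as a change of coordinates.
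The third equation is unchanged, since its components are linear combinations of
the pairings of the components of~$y$.
The second becomes $y_1\pm\sqrt{-1}\,y_2=0$.
It determines $y_1$ and implies $q(y_1)+q(y_2)=0$.
The variables $y_2$ and $c_i$ with $i\ne1$ are now free.
We have removed $1+\dim U$ variables and as many equations.
\end{proof}

\begin{lmm}
\label{slice_lmm}
Suppose $1$ is a root index of~\eqref{model_e} and an algebraic group $H$ acts linearly on $O$ and all~$U_i$,
so that all $q_i$ are equivariant.
Let $H_1\subset H$ and $\Sigma\subset U_1$ be smooth locally closed subvarieties such that
$H_1\times\Sigma\to U_1$ is an open immersion whose image contains~$x_1(w)$.
Suppose also that $O=O_1\oplus O'$ and that $\Sigma$ is identified with an open subset of $O_1\times U_1'\times\A^{b'}$ so that
$$q_1(z,y,\cdot)=\big(z,q_1'(y)\big)$$
for a quadratic map $q_1'\colon U_1'\to O'$.
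Then \eqref{model_e} is equivalent to the system with target $O'$ given by $q_1'$ and by
the projections to $O'$ of the $q_i$ with $i\ne1$.
\end{lmm}

\begin{proof}
Write $x_1=g\cdot x_1'$ with $g\in H_1$ and $x_1'\in\Sigma$, and put $x_i=g\cdot x_i'$ for $i\ne1$.
Then $F(x)=g\cdot F(x')$.
The $O_1$-component of $F(x')=0$ expresses $z$ in terms of the other variables, and the $O'$-component does not involve~$z$.
\'Etale coordinates on $H_1$ become free.
\end{proof}

\subsection{Reduced Presentations}

We call a presentation {\it reduced} if, for every root index~$i$, we have $x_i(w)=0$ and
the derivative of $q_i$ vanishes only at $0\in U_i$.

\begin{prp}
\label{red_prp}
The stack $M$ has a reduced presentation at every point.
\end{prp}

\begin{proof}
We start with Proposition~\ref{pres_prp} and treat each factor of $X$ separately.
If the system \eqref{hat_e} has no root index, there is nothing to do.
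Otherwise Lemma~\ref{hat_lmm} replaces it by a system in which all $q_i$ are of one of the kinds (a)--(f),
with the same $E$ and~$E'$.

Suppose that $x_1(w)\ne0$ for a root index $1$ of such a system.
We show that the system is equivalent to another one of one of these kinds, with smaller $\sum_i\dim U_i$.
We use two normalizations under $\mathrm{GL}(E)$, each valid after a suitable choice of a basis $e_1,e_2,\ldots$ of~$E$.
\begin{itemize}
\item A vector near a given nonzero vector is uniquely $g\cdot e_1$, where $g$ fixes all other basis vectors.
The same applies to covectors.
\item Let $E_2=\lr{e_1,e_2}$ and $E_3=\lr{e_3,e_4,\ldots}$.
An element of $\Lambda^2E$ near a given nonzero element is uniquely
$(ce_1+v_1)\wedge(e_2+v_2)+a'$, with $c\ne0$, $v_1,v_2\in E_3$, and $a'\in\Lambda^2E_3$.
It is thus uniquely $g\cdot(e_1\wedge e_2+a')$,
where $g$ takes $e_1$ to $ce_1+v_1$, takes $e_2$ to $e_2+v_2$, and fixes~$E_3$.
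\end{itemize}
In each case, the elements $g$ form the subvariety $H_1$ of Lemma~\ref{slice_lmm}.

{\it Kind (a).} By symmetry, we can assume that $a\ne0$, and we normalize $a=e_1$.
Then $q_1=e_1\otimes b$.
Lemma~\ref{slice_lmm} applies with $O_1=e_1\otimes E'$ and $q_1'=0$.
The new system is of kind (a) for $E/\K e_1$ and~$E'$.

{\it Kind (b).} We again normalize $a=e_1$.
Lemma~\ref{slice_lmm} applies with $O_1=e_1\wedge E$ and $q_1'=0$.
The new system is of kind (b) for $E/\K e_1$.

{\it Kind (c).} Write $a=ce_1+y$ with $y$ in a complement of~$\K e_1$, chosen so that $c_1(w)\ne0$.
Then $a^2=(c^2,2cy,y^2)$.
Lemma~\ref{hat_lmm} gives a system of kind (c) for $E/\K e_1$.

{\it Kind (d).} First consider any splitting $E=O_1\oplus O'$ and a basis $\{o_j\}$ of~$O_1$. Write
$$a=a''+\sum_jo_j\wedge v_j+a',\qquad a''\in\Lambda^2O_1,\quad v_j\in O',\quad a'\in\Lambda^2O',$$
and let $b'=b|_{O'}$.
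The projection of $\iota_ba$ to $O'$ is $\sum_jb(o_j)v_j+\iota_{b'}a'$.
So the projection of either map of kind (d) is a sum of maps of kind (d) in separate variables.
It remains to check the hypothesis of Lemma~\ref{slice_lmm} on~$q_1$. There are four cases.
\begin{itemize}
\item If $q_1=cv$ and $c\ne0$, take $H_1$ trivial, $O_1=E$, and $z=cv$.
\item If $q_1=cv$ and $v\ne0$, normalize $v=e_1$ and take $O_1=\K e_1$.
\item If $q_1=\iota_ba$ and $b\ne0$, normalize $b=e_1^*$.
Then $q_1$ is a linear surjection onto $O_1=\ker e_1^*$.
\item If $q_1=\iota_ba$ and $a\ne0$, normalize $a=e_1\wedge e_2+a'$.
Take $O_1=E_2$, $O'=E_3$, $z=\iota_b(e_1\wedge e_2)$, and $q_1'=\iota_{b'}a'$.
\end{itemize}
In the first three cases, $q_1'=0$.

{\it Kind (e).} We normalize $a=e_1\wedge e_2+a'$.
Since $\dim E_3=3$, we have $q_1=e_1\wedge e_2\wedge a'$.
Lemma~\ref{slice_lmm} applies with
$$O_1=\Lambda^2E_2\otimes\Lambda^2E_3,\qquad O'=E_2\otimes\Lambda^3E_3\approx E_2,\qquad q_1'=0.$$
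For $a=ce_1\wedge e_2+\sum_{j=3}^5v_j\wedge e_j+a'$, with $v_j\in E_2$,
the projection of $\frac12a\wedge a$ to $O'$ is $\sum_jv_j\wedge(e_j\wedge a')$.
The three scalars $e_j\wedge a'$ are coordinates on $\Lambda^2E_3$.
The new system is thus of kind (d) for~$E_2$.

{\it Kind (f).} We take $H=\mathrm{Spin}_{10}$.
Its Weyl group permutes the sixteen weights of the half-spin representation transitively,
so we can assume that $c\ne0$.
Let $H_1$ be the unipotent subgroup of exterior multiplications by $1+n+\frac12n\wedge n$, with $n\in\Lambda^2E$.
Let $\Sigma=\{c\ne0,~a=0\}$. On $\Sigma$ we have $q_1=(cb,0)$.
Lemma~\ref{slice_lmm} applies with $O_1=\Lambda^4E$, $O'=E$, and $q_1'=0$.
The new maps are $\iota_ba$, which are of kind~(d).

Since $\sum_i\dim U_i$ decreases, the process ends with $x_i(w)=0$ for all root indices.
The same computations show that the derivative of a nonzero map of any of the six kinds is nonzero away from the origin.
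\end{proof}

\subsection{Strata and Cone Charts}
\label{chart_subs}

We now read off the local structure of the strata from a reduced presentation at~$f$.
Let $\si$ be the type of~$f$, and let $\aleph$ be the set of the $m$ nodes joining the active trees to the core.
By~(P1), if $i$ is not a root index, then $\ze_i$ contains exactly one factor $t_e$ with $e\in\aleph$. Let
$$Z=\big\{t_e=0~\forall\,e\in\aleph;~~x_i=0~\hbox{for all root indices}~i\big\}.$$
This is a linear space contained in~$V$.

\begin{lmm}
\label{strata_lmm}
At every point of $W$, we have $h\le h(f)$ and $\lambda\ge\lambda(\si)$.
Both are equalities exactly on $\psi^{-1}(Z)$, and this is the set of points of type~$\si$.
\end{lmm}

\begin{proof}
Smoothing a node not in $\aleph$ does not change $d_0$, $m$, or~$J$.
Smoothing a node in $\aleph$ merges a component $v$ into the core and removes one active tree from the count.
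If $f$ is nonconstant on~$v$, then $2d_0$ increases by at least~$2$.
If $f$ is constant on~$v$, then $v$ has at least two other special points.
Each is a marked point, or leads to an active tree, or leads to an inactive tree, which carries a marked point.
So each adds at least $1$ to $m+|J|$.
In both cases $\lambda$ increases.
Smoothing the nodes one at a time, we find that $\lambda\ge\lambda(\si)$, with equality exactly where $t_e=0$ for all $e\in\aleph$.
On this locus, $d_0$, $m$, and $J$ are constant and $F=\sum q_i(x_i)$, summed over the root indices.
Since the presentation is reduced, (P2) shows that $h=\dim O$ at a point of this locus if and only if the point lies over~$Z$.
Finally, $h\le\dim O$ everywhere.
\end{proof}

Thus each $M_\si$ is locally closed and smooth, and the ordering by $h$ and $\lambda$ in Subsection~\ref{descr_subs} is admissible.
We call two morphisms from a scheme to $M$ {\it alike} if they give the same preimage of each substack $M_{\tau,n}$,
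with $\tau\in\cA$ and $n\ge1$, and the same preimage of the open set of maps with smooth domains.

\begin{dfn}
\label{chart_dfn}
A {\tt cone chart} at a point of $M_\si$ consists of a pointed scheme $(W,w)$, a smooth morphism $\phi\colon W\to M$ taking $w$ to this point,
and an \'etale morphism $\psi\colon W\to V=\Spec R$, where $R=\bigoplus_{n\ge0}R_n$ is a finitely generated graded algebra, such that
\begin{enumerate}
\item[(C1)] the subscheme $Z=\Spec R_0$ of $V$ is smooth, and $\phi^{-1}(M_{\si,n})$ is defined by the pullback of the ideal~$R_{\ge n}$;
\item[(C2)] the morphisms $\phi(w_1)$ and $\phi(w_2)$ are alike on the scheme
$$\big\{(w_1,\ep,w_2)\in W\times\Gm\times W\colon\psi(w_1)=\ep\cdot\psi(w_2)\big\}.$$
\end{enumerate}
\end{dfn}

\begin{prp}
\label{chart_prp}
Every reduced presentation at a point of $M_\si$ is a cone chart for a suitable grading.
\end{prp}

\begin{proof}
Suppose there are root indices.
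Give degree $1$ to their variables~$x_i$, degree $2$ to the $t_e$ with $e\in\aleph$, and degree $0$ to all other variables.
Then $F$ is homogeneous of degree~$2$.
Modulo $\cT=(t_e\colon e\in\aleph)$, the equations are quadratic in the root variables.
So $\cT\ne\cI$ at every point of~$Z$, and $R_{\ge n}=\sum_{a+2b\ge n}\cI^a\cT^b$.

If there are no root indices, give degree $1$ to the $t_e$ with $e\in\aleph$ and degree $0$ to all other variables.
Then $F$ is homogeneous of degree~$1$, $\cT=\cI$, and $R_{\ge n}=\cI^n$.
In both cases, (C1) follows from Lemma~\ref{strata_lmm} and~\eqref{filt_e}.

On the scheme in~(C2), the functions $t_e(w_1)$ and $t_e(w_2)$ differ by a unit for every node~$e$.
The dimension in (P2) is $\Gm$-invariant, because $F$ is homogeneous.
Thus the two smooth morphisms to $M$ induce the same type function and, along each stratum, the same ideals $\cI$ and~$\cT$.
This proves~(C2).
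\end{proof}

\section{The Blowup Construction}
\label{bl_sec}

\subsection{Blowups of Cones}
\label{blcone_subs}

Let $\{\cI_n\}$ be a decreasing multiplicative filtration by ideals with finitely generated Rees algebra, and let $\cI_n=\cO$ for $n\le0$.
The {\it weighted blowup} along it is the quotient stack by $\Gm$ of the open subset of
$$\Spec\bigoplus_{n\in\Z}\cI_n\ep^{-n}$$
on which the terms with $n>0$ do not all vanish; see \cite{QR} and~\cite{Wl}.
It is proper over the base, is an isomorphism outside the zero locus of~$\cI_1$, and commutes with flat base change.
If $\cI_n=\cI_1^n$, it is the ordinary blowup.

\begin{lmm}
\label{blcone_lmm}
Let $V=\Spec R$ and $Z$ be as in Definition~\ref{chart_dfn}.
The weighted blowup of $V$ along $\{R_{\ge n}\}$ is
$$\big[\big((V-Z)\times\A^1\big)\big/\Gm\big],\qquad\hbox{where}\quad\mu\cdot(x,\ep)=(\mu\cdot x,\mu^{-1}\ep),$$
and the blowdown map is $(x,\ep)\mapsto\ep\cdot x$.
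\end{lmm}

\begin{proof}
The $\K[\ep]$-algebra homomorphism $R[\ep]\to\bigoplus_nR_{\ge n}\ep^{-n}$ that takes $r\in R_n$ to $r\ep^{-n}$ is an isomorphism.
It takes the ideal generated by $R_{\ge1}$ to the ideal generated by the terms with $n>0$.
Its inverse takes $r\in R_n\subset R_{\ge0}\ep^0$ to~$\ep^nr$.
\end{proof}

\subsection{Inductive Construction}
\label{ind_subs}

In this subsection we use only the existence of cone charts.
We fix one at each point of each~$M_\si$.
An ideal sheaf $\fa$ on $M$ is {\it homogeneous} if, in each of these charts,
$\phi^*\fa$ is generated near $w$ by elements of a single~$R_n$.
It has {\it degree zero} if one can always take $n=0$.
Here and below, the pullback of an ideal means the ideal that it generates.

\begin{prp}
\label{ind_prp}
For every $j=0,\ldots,p$, the stack $M^j$ is well-defined and has the following properties.
\begin{enumerate}
\item[(I1)] The morphism $\pi_j\colon M^j\to M$ is proper and is an isomorphism over~$M_{>j}$.
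\item[(I2)] Every point of $M^j$ is in the image of a smooth morphism $a\colon Y\to M^j$ for which there is a smooth morphism
$$(b,\ep_1,\ldots,\ep_c)\colon Y\lra M_{>j}\times\A^c$$
such that $(\pi_ja)^{-1}(M_{>j})$ is the set $Y^\circ=\{\ep_1\cdots\ep_c\ne0\}$, and $\pi_ja$ and $b$ are alike on~$Y^\circ$.
\item[(I3)] Given a homogeneous ideal sheaf~$\fa$, these data can be chosen so that $(\pi_ja)^*\fa$ is $b^*\fa$ times a monomial in the~$\ep_i$.
The monomial is $1$ if $\fa$ has degree zero.
\end{enumerate}
\end{prp}

\begin{proof}
For $j=0$, we take $a=b$ and $c=0$.
Suppose the claims hold for~$j$, and let $\si=\si_{j+1}$.
The substack $M_{\si,n}$ is closed in~$M_{>j}$.
Schematic closure commutes with smooth base change, so by (I2) the preimage under $a$ of its closure $\ov M_{\si,n}\subset M^j$
is the closure of $b^{-1}(M_{\si,n})\cap Y^\circ$.
Since $b^{-1}(M_{\si,n})$ is flat over~$\A^c$, we obtain
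\begin{equation}\label{center_e}
a^{-1}\big(\ov M_{\si,n}\big)=b^{-1}\big(M_{\si,n}\big).
\end{equation}
By~(C1), the filtration defining $M^{j+1}$ is thus locally a smooth pullback of~$\{R_{\ge n}\}$.
So $M^{j+1}$ is well-defined and satisfies~(I1).
Away from the blowup locus, the open sets $Y-b^{-1}(M_\si)$ give (I2) and~(I3).

Suppose $y_0\in b^{-1}(M_\si)$.
Take the cone chart $(\phi,\psi)$ at $b(y_0)$, and shrink $W$ so that $\phi(W)\subset M_{>j}$
and the description of $\phi^*\fa$ holds on all of~$W$.
Replacing $Y$ by a smooth cover of $Y\times_MW$, we can assume that $b=\phi\circ b_1$,
where $b_1(y_0)=w$ and $(b_1,\ep_1,\ldots,\ep_c)\colon Y\to W\times\A^c$ is smooth.
Let $W^*=W-\psi^{-1}(Z)$ and
$$Y'=\big\{(y,w',\ep_{c+1})\in Y\times W^*\times\A^1\colon\psi(b_1(y))=\ep_{c+1}\cdot\psi(w')\big\}.$$
By \eqref{center_e} and Lemma~\ref{blcone_lmm}, $Y'$ is smooth over $Y\times_{M^j}M^{j+1}$.
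This gives a smooth morphism $a'\colon Y'\to M^{j+1}$.

A point of the blowup over $y_0$ is represented by a pair $(x,0)$ with $x\in V-Z$ and $0\cdot x=\psi(w)$.
The closure of the $\Gm$-orbit of $x$ contains~$\psi(w)$, so the orbit meets the open set~$\psi(W)$.
Hence $Y'$ covers all points over~$y_0$.

Let $b'=\phi(w')$. This morphism takes values in~$M_{>j+1}$.
The projection $Y'\to W^*\times\A^{c+1}$ is a base change of the smooth morphism $Y\to V\times\A^c$.
So $(b',\ep_1,\ldots,\ep_{c+1})$ is smooth.
A point of $Y'$ lies over the blowup locus if and only if $\ep_{c+1}=0$.
The preimage of $M_{>j+1}$ under $\pi_{j+1}a'$ is therefore $\{\ep_1\cdots\ep_{c+1}\ne0\}$.
On this set, $\pi_{j+1}a'=\pi_ja$ and $b$ are alike by~(I2), while $b$ and $b'$ are alike by~(C2).
This proves (I2) for $j+1$.
Finally, (I3) follows from $r(\ep\cdot x)=\ep^nr(x)$ for $r\in R_n$.
\end{proof}

\subsection{Proof of Theorem~\ref{main_thm}}
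\label{pf_subs}

(1) We apply Proposition~\ref{ind_prp} with $j=p$.
Since $M_{>p}=M^{\eff}$ is smooth, so is each~$Y$, and thus so is~$\wt M$.
Since $Y^\circ$ is dense in~$Y$, the preimage of $M^{\eff}$ is dense in~$\wt M$.
The maps with singular domains form a normal crossings divisor $\partial$ in~$M^{\eff}$,
because $M^{\eff}$ is smooth over the stack of prestable curves.
By~(I2), the boundary of $\wt M$ pulls back to $b^{-1}(\partial)\cup\{\ep_1\cdots\ep_c=0\}$, which has normal crossings.
The substacks $M_{\si,n}$ are invariant under the connected automorphism group of~$X$, so its action lifts at each step.

An ordering is admissible if and only if $\si$ precedes $\tau$ whenever $\si\ne\tau$ and $M_\si$ meets the closure of~$M_\tau$.
The admissible orderings are thus the linear extensions of a partial ordering.
Any two of them are connected, through admissible orderings, by transpositions of adjacent elements.
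If $\si_{j+1}$ and $\si_{j+2}$ can be transposed, then both strata are closed in~$M_{>j}$.
Then \eqref{center_e} applies to both, and their closures in $M^j$ are disjoint.
So the two blowups commute.

(2) By~\eqref{center_e} with $n=1$, the blowup locus is smooth.
It is proper and contains $M_\si$ as a dense open substack.
The generic point of an irreducible component of $M$ lies in $M^{\eff}$ or in some~$M_\si$.
The component is then the closure of a connected component of this smooth stack.

(3) Near a point $[C,f]$ of~$M$, choose a general section of~$\cL$.
Its pullback identifies $\ev^*\cL$ with $\cO(\Delta)$, where $\Delta$ lies in the smooth locus
and meets exactly those vertices on which $f$ is nonconstant.
By~\eqref{pair_e}, the image of the last arrow in \eqref{res_e} is the ideal
$$\fa=\big(\ze_v\colon f~\hbox{is nonconstant on}~v\big).$$
This is the zeroth Fitting ideal of $R^1\pi_*\ev^*\cL$, so it is defined on all of~$M$.
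It is homogeneous: either it is the unit ideal, or each generator contains exactly one $t_e$ with $e\in\aleph$.
It is the unit ideal on~$M^{\eff}$, because $h=\dim X$ if the core is contracted.
By~(I3), its pullback to $\wt M$ is invertible.
Over~$\wt M$, the last arrow in \eqref{res_e} is therefore a surjection from a vector bundle of rank $\lr{c_1(\cL),\beta}$ onto a line bundle.
The claim now follows from~\eqref{res_e}.

(4) If $X=\P^n$, then $h=n$ when the core is contracted.
Otherwise $h=0$, by the Euler sequence.
The types in $\cA$ are thus $(n;0,m,J)$.
There are no root indices at such points, so all blowups are ordinary.
The parameters $t_e$ with $e\notin\aleph$ are among the coordinates on~$Z$.
A general point of $M_\si$ therefore has a smooth core with $m$ smooth rational curves attached.
So the closure of $M_\si$ is the subvariety indexed in \cite[Subsection~1.2]{VZ} by $m$ and $J_P=J$.
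Smoothing nodes while keeping the core contracted cannot decrease $m$ or~$J$.
Thus the orderings used in \cite{VZ} are admissible, and the two sequences of blowup loci agree.
Since $\wt M$ is reduced and $M^{\eff}$ is dense in it, it is the proper transform of the main component. \qed

\section{Proof of Theorem~\ref{gr_thm}}
\label{gr_sec}

\subsection{Bilinear Equations}
\label{bilin_subs}

In this section $X=\Gr(r,N)$ and the characteristic is arbitrary.
A splitting $\K^N=E\oplus E'^*$ with $\dim E=r$ identifies the big cell with $\fn=E\otimes E'$:
a homomorphism $x\colon E'^*\to E$ corresponds to the quotient $(\mathrm{id},x)\colon\K^N\to E$.
The cone $\wh Y$ consists of the tensors of rank one.
Lemma~\ref{polar_lmm} and steps (1)--(4) in the proof of Proposition~\ref{pres_prp} do not depend on the characteristic.

In place of step~(5), we use the smooth surjection $(E-0)\times(E'-0)\to\wh Y$ to write
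$$u_\nu=a_\nu\otimes b_\nu,\qquad a_\nu\in A_\nu\otimes E,\quad b_\nu\in A_\nu\otimes E'.$$
We expand $a_\nu$ in a basis of $A_\nu$ and $b_\nu$ in the dual basis for $\lr{\cdot,\cdot}_\nu$.
By~\eqref{pair_e}, we obtain a presentation with
\begin{equation}\label{bilin_e}
F=\sum_{i\in I}\ze_i\,a_i\otimes b_i,\qquad a_i\in E,\quad b_i\in E',\quad|I|=d.
\end{equation}

The sheaf $f^*Q$ is the subsheaf of $E\otimes\cO(\Delta)$ generated by the image of~$\K^N$.
Since $b_\nu$ vanishes nowhere, it is generated near $\Delta_\nu$ by $E\otimes\cO$ and~$a_\nu/z_\nu$.
Thus $H^1(C,f^*Q)$ is the cokernel of
$$\bigoplus_\nu A_\nu\lra E\otimes H^1(C,\cO)\approx E,\qquad(g_\nu)\mapsto\sum_\nu\Res_{\Delta_\nu}\frac{g_\nu a_\nu\eta}{z_\nu}.$$
In other words, at every point of~$W$,
\begin{equation}\label{hprime_e}
h'=\dim E-\dim\mathrm{Span}\{\ze_ia_i\colon i\in I\}.
\end{equation}

\subsection{Desingularization and Embeddings}

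Suppose $a_1(w)\ne0$ for a root index~$1$.
We apply Lemma~\ref{slice_lmm} as for kind (a) in Proposition~\ref{red_prp}; this step is valid in all characteristics.
It normalizes $a_1=e_1$, expresses $b_1$ as a linear combination of the other~$b_i$, and replaces $E$ by~$E/\K e_1$.
Both \eqref{bilin_e} and \eqref{hprime_e} keep their form.
We repeat this until $a_i(w)=0$ for all root indices, without ever normalizing the~$b_i$.

Now give degree $1$ to the $a_i$ for root indices $i$ and to the $t_e$ with $e\in\aleph$, and degree $0$ to all other variables.
Then $F$ is homogeneous of degree~$1$.
The zero locus $Z$ of the variables of degree $1$ is a linear space in~$V$, and $R_{\ge n}$ is the $n$th power of its ideal.
Where $t_e=0$ for all $e\in\aleph$, equation \eqref{hprime_e} shows that $h'=\dim E$ exactly over~$Z$.
So Lemma~\ref{strata_lmm} holds for~$h'$.
The right side of \eqref{hprime_e} is $\Gm$-invariant.
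We therefore have cone charts for the new strata and the filtrations~$\{\cI^n\}$.

The bundle $TX$ is a quotient of~$Q^{\oplus N}$, so $h'=0$ implies $h=0$.
Proposition~\ref{ind_prp} and the proofs of (1)--(3) in Subsection~\ref{pf_subs} now apply without change.

Suppose next that $d\ge N$ and $C$ is smooth.
The original equation \eqref{bilin_e} says that $a\colon\K^d\to E$ vanishes on the image of $b\colon E'^*\to\K^d$.
This image has codimension at least $d-(N-r)\ge r$.
For fixed~$b$, a general solution $a$ is thus surjective.
By~\eqref{hprime_e}, $f$ is in the closure of $\{h'=0\}$.
Conversely, the maps with smooth domains are dense in $\{h'=0\}$.
This completes the proof of Theorem~\ref{gr_thm}(1).

For~(2), let $M'=\ov\M_{1,k}(\Gr(r,N'),d)\subset M$.
At a point of~$M'$, choose $E$ to be general and choose $E'^*$ to contain the kernel of $\K^N\to\K^{N'}$.
Let $E''\subset E'$ be the annihilator of this kernel.
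The smaller Grassmannian meets the big cell in $E\otimes E''$.
Since the $a_\nu$ vanish nowhere, $M'$ is defined in \eqref{bilin_e} by linear conditions:
all $b_i$ lie in~$E''$, and the value of the map along the chosen section lies in $E\otimes E''$.
Each eliminated $b_i$ is a combination of the remaining ones, so its condition follows from theirs.

The ideal of $M'$ is thus homogeneous of degree zero, and the cone charts of $M$ restrict to cone charts $V'\subset V$ of~$M'$.
In particular, $M'_{\si,n}=M_{\si,n}\cap M'$.
Suppose the $j$th blowup of $M'$ is $M^j\times_MM'$.
By~(I3), its preimage in a chart $Y$ is $b^{-1}(M')$.
The argument for \eqref{center_e} shows that its next blowup locus pulls back to $b^{-1}(M'_\si)$.
Since $V'$ is defined in $V$ by equations of degree zero,
Lemma~\ref{blcone_lmm} shows that the blowup of $V'$ is the full preimage of $V'$ in the blowup of~$V$.
So the next blowup of $M'$ is $M^{j+1}\times_MM'$, and (2) follows by induction. \qed

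\section{Proof of Proposition~\ref{ex_prp}}
\label{ex_sec}

\subsection{A Point with Two Branches}

We use the notation of Subsection~\ref{bilin_subs}, with bases $e_0,e_1,e_2$ of $E$ and $e_0',e_1',e_2'$ of~$E'$.
Let $C$ consist of a smooth core and two rational tails.
On the core, let $f=g\,e_0\otimes e_0'$, where $g$ is a function with three simple poles away from the nodes.
On each tail, let $f$ be a rational function with at least two poles, all simple and with residues of rank one.
These residues can be prescribed arbitrarily, and the total degree can be any $d\ge7$.
Denote by bars the images in $E/\C e_0$ and $E'/\C e_0'$.
We choose the residues $a_i\otimes b_i$ on the $j$th tail so that the $\bar a_i$ span $E/\C e_0$ and
$$F_j\equiv\sum_{i~\mathrm{on~tail}~j}\bar a_i\otimes\bar b_i\quad\hbox{has the value}\quad\bar e_j\otimes\bar e_j',\qquad j=1,2.$$

There are three root indices.
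We eliminate the first by normalizing $a_1=e_0$ and the second by normalizing $b_2=e_0'$, as for kind~(a).
What remains is the equation of $2\times2$ matrices
$$x\otimes y+t_1F_1+t_2F_2=0,$$
where $x=\bar a_3$ and $y=\bar b_3$ vanish at~$f$.
By the spanning condition, the entries of $F_1$ and $F_2$ are part of a system of local coordinates.
Near~$f$, the pencil spanned by $F_1$ and $F_2$ has two members of rank one, close to $\bar e_1\otimes\bar e_1'$ and $\bar e_2\otimes\bar e_2'$.
In suitable bases depending on $F_1$ and~$F_2$, we thus have
$t_1F_1+t_2F_2=\mathrm{diag}(\tau_1,\tau_2)$, where $\tau_1$ and $\tau_2$ are independent linear forms in $t_1$ and~$t_2$.
The equations become
$$\tau_1=-x_1y_1,\qquad\tau_2=-x_2y_2,\qquad x_1y_2=x_2y_1=0.$$
Two of the local components of this scheme are given by $x_1=y_1=0$ and by $x_2=y_2=0$.
At a general point of either, $F_1$ and $F_2$ are invertible and $t_1F_1+t_2F_2$ has rank one.
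So $t_1t_2\ne0$, and $h=0$ by~(P2).
Both components are therefore branches of $M^{\main}$ at~$f$.
A desingularization surjects onto the normalization, so its fiber over $f$ is disconnected.
This proves~(1).

\subsection{A Singular Stratum for a Flag Variety}

Let $C$ be a smooth genus-one curve.
A map to $X$ is a flag of subbundles $S_1\subset\ldots\subset S_4$ of~$\cO^6$.
For the given class, $S_1$, $S_2/S_1$, and $S_3/S_2$ have degree~$-2$, and $S_4/S_3$ has degree~$2$.
Let $H$ be the open set of maps from $C$ for which $Q=\cO^6/S_3$ is semistable.
The bundle $Q$ has rank $3$ and slope~$2$.
Since $H^0(S_3)=0$, the map $\C^6\to H^0(Q)$ is an isomorphism.

We use two exact equivalences, both valid in families, including families of curves.
First, the Fourier-Mukai transform identifies semistable bundles of slope $2$ with torsion sheaves on $\mathrm{Pic}^2(C)$,
taking rank to length; see \cite{At} and \cite[Chapter~14]{Po}.
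In particular, such bundles are iterated extensions of line bundles of degree~$2$ and are globally generated.
Second, the functor
$$K(Q)=\ker\big(H^0(Q)\otimes\cO\lra Q\big)$$
identifies them with semistable bundles of slope~$-2$. Its inverse is $S\mapsto K(S^*)^*$.
Since $S_3=K(Q)$, a point of $H$ consists of a torsion sheaf of length~$3$, a complete flag of subsheaves,
another subsheaf of length~$1$, and a basis of~$H^0(Q)$.

Take $f\in H$ with torsion sheaf $\cO/(z^3)$, where $z$ is a local coordinate.
The nearby sheaves are $\cO/(g)$, with $g$ a monic cubic polynomial in~$z$.
Their automorphisms form a smooth group scheme of relative dimension~$3$.
A complete flag is a factorization $g=(z-z_1)(z-z_2)(z-z_3)$, and a subsheaf of length $1$ is a root $z_0$ of~$g$.
Up to smooth morphisms, both $H$ and $M$ are thus given near $f$ by
\begin{equation}\label{xyz_e}
(z_0-z_1)(z_0-z_2)(z_0-z_3)=0
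\end{equation}
at the origin of~$\A^4$. Moreover, $\dim H=3-3+36=36$ near~$f$.

The bundle $f^*TX$ has a filtration whose quotients are the bundles of homomorphisms from earlier to later graded pieces of the flag.
Its degree is therefore that of $S_3^*\otimes Q$, which is also~$36$.
It follows that $h=\dim TH-\dim H$ near~$f$.
So $h=0$ at the smooth points of \eqref{xyz_e} and $h=1$ at its singular points.
Only one stratum $M_\si$ meets a neighborhood of~$f$, and it is the singular locus of~\eqref{xyz_e}.
This locus has three branches at~$f$, which proves~(2). \qed

\begin{thebibliography}{CMMP}

\bibitem[AO]{AO} D.~Abramovich and F.~Oort,
{\it Stable maps and Hurwitz schemes in mixed characteristics},
Contemp. Math. 276 (2001), 89--100.

\bibitem[At]{At} M.~Atiyah,
{\it Vector bundles over an elliptic curve},
Proc. London Math. Soc. 7 (1957), 414--452.

\bibitem[BC]{BC} L.~Battistella and F.~Carocci,
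{\it A smooth compactification of the space of genus two curves in projective space:
via logarithmic geometry and Gorenstein curves},
Geom. Topol. 27 (2023), 1203--1272.

\bibitem[BNR]{BNR} L.~Battistella, N.~Nabijou, and D.~Ranganathan,
{\it Curve counting in genus one: elliptic singularities and relative geometry},
arXiv:1907.00024.

\bibitem[BHMM]{BHMM} C.~Boyer, J.~Hurtubise, B.~Mann, and R.~Milgram,
{\it The topology of the space of rational maps into generalized flag manifolds},
Acta Math. 173 (1994), 61--101.

\bibitem[Br]{Br} A.~Brugui\`eres,
{\it The scheme of morphisms from an elliptic curve to a Grassmannian},
Compositio Math. 63 (1987), 15--40.

\bibitem[CMMP]{CMMP} A.~Cobos Rabano, E.~Mann, C.~Manolache, and R.~Picciotto,
{\it Higher genus reduced Gromov-Witten invariants via desingularizations of sheaves},
arXiv:2310.06727.

\bibitem[HL]{HL} Y.~Hu and J.~Li,
{\it Genus-one stable maps, local equations, and Vakil-Zinger's desingularization},
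Math. Ann. 348 (2010), 929--963.

\bibitem[HLN]{HLN} Y.~Hu, J.~Li, and J.~Niu,
{\it Genus two stable maps, local equations and modular resolutions},
arXiv:1201.2427.

\bibitem[Kl]{Kl} S.~Kleiman,
{\it The transversality of a general translate},
Compositio Math. 28 (1974), 287--297.

\bibitem[LM]{LM} J.~Landsberg and L.~Manivel,
{\it On the projective geometry of rational homogeneous varieties},
Comment. Math. Helv. 78 (2003), 65--100.

\bibitem[MP]{MP} R.~MacPherson and C.~Procesi,
{\it Making conical compactifications wonderful},
Selecta Math. 4 (1998), 125--139.

\bibitem[PP]{PP} B.~Pasquier and N.~Perrin,
{\it Elliptic curves on some homogeneous spaces},
arXiv:1105.5320.

\bibitem[Po]{Po} A.~Polishchuk,
{\it Abelian Varieties, Theta Functions and the Fourier Transform},
Cambridge University Press, 2003.

\bibitem[QR]{QR} M.~H.~Quek and D.~Rydh,
{\it Weighted blow-ups}, preprint.

\bibitem[RSW1]{RSW1} D.~Ranganathan, K.~Santos-Parker, and J.~Wise,
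{\it Moduli of stable maps in genus one and logarithmic geometry I},
arXiv:1708.02359.

\bibitem[RSW2]{RSW2} D.~Ranganathan, K.~Santos-Parker, and J.~Wise,
{\it Moduli of stable maps in genus one and logarithmic geometry II},
arXiv:1709.00490.

\bibitem[VZ]{VZ} R.~Vakil and A.~Zinger,
{\it A desingularization of the main component of the moduli space of genus-one stable maps into $\P^n$},
Geom. Topol. 12 (2008), 1--95; arXiv:math/0603353.

\bibitem[Wl]{Wl} J.~W{\l}odarczyk,
{\it Functorial resolution by torus actions},
arXiv:2203.03090.

\end{thebibliography}

\end{document}
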